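\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Inversion and the index of M2-branes]
{Inversion of multilateral series and the superconformal index of M2-branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-triangular infinite matrix, indexed by the multisets of
$N$ points in $\Z^2$, which is its own inverse. It is obtained by summing a
multilateral series attached to Macdonald's difference operators. By inverse
relations we prove, for every $N$ and with all fugacities, that the
superconformal index of the ABJM theory at level one equals that of the ADHM
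theory, and that at levels one and two it has the symmetry predicted by
$\mathcal N=8$ supersymmetry. We also prove mirror symmetry for the indices
of circular quivers with equal ranks.
\end{abstract}

\maketitle

\section{Introduction}\label{sec0}

The superconformal index of the $U(N)_k\times U(N)_{-k}$ theory of Aharony,
Bergman, Jafferis and Maldacena~\cite{abjm} is the multilateral series
\begin{multline}\label{abjmgl}
I_k=\frac1{N!^2}\sum_{m,n\in\Z^N}q^{d(m,n)/2}\,
\CT\Big[z^{km}w^{-kn}\,V_m(z)V_n(w)\\
\times\prod_{i,j=1}^N
\chi(a_1z_i/w_j,\,a_2w_j/z_i,\,a_3z_i/w_j,\,a_4w_j/z_i;\,m_i-n_j)\Big],
\end{multline}
see Kim~\cite{kim} and Imamura and Yokoyama~\cite{iy}. Here $k\ge1$,
$q=a_1a_2a_3a_4$, $\CT$ is the constant term in $z$ and $w$, and
\begin{gather*}
\chi(y_1,\dots,y_r;l)=\prod_{i=1}^r
\frac{(q^{1+|l|/2}/y_i;q)_\infty}{(q^{|l|/2}y_i;q)_\infty},\qquad
V_m(z)=\prod_{i\ne j}(1-q^{|m_i-m_j|/2}z_i/z_j),\\
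d(m,n)=\sum_{i,j}|m_i-n_j|-\langle m\rangle-\langle n\rangle,\qquad
\langle m\rangle=\sum_{i<j}|m_i-m_j|.
\end{gather*}
This formal power series counts, with signs, the protected operators of $N$
M2-branes on $\mathbb C^4/\Z_k$.

Two conjectures on \eqref{abjmgl} come from this interpretation. For $k=1$
the same branes are described by the ADHM theory, a $U(N)$ gauge theory with
one adjoint and one fundamental hypermultiplet. The first conjecture is that
$I_1$ equals the index of that theory,
\begin{multline}\label{adhmgl}
J=\frac1{N!}\sum_{m\in\Z^N}\CT\Big[V_m(z)
\prod_{i,j=1}^N\chi(a_1z_i/z_j,\,a_2z_i/z_j,\,a_3a_4z_i/z_j;\,m_i-m_j)\\
\times\prod_{i=1}^Na_3^{\max(m_i,0)}a_4^{\max(-m_i,0)}\,
\chi(\sqrt{a_1a_2}\,z_i,\sqrt{a_1a_2}/z_i;\,m_i)\Big].
\end{multline}
The second is that $I_1$ and $I_2$ are symmetric in $a_1,a_2,a_3,a_4$. This
expresses the enhancement of supersymmetry from $\mathcal N=6$ to
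$\mathcal N=8$ at these two levels (see \cite{abjm},\cite{bk}).

Initial terms of the series have been compared for small $N$ by Gang, Koh,
Lee and Park~\cite{gklp} and, with all fugacities, by Hayashi, Nosaka and
Okazaki~\cite{hno}, who also treat the Coulomb and Higgs limits. Mirror
identities for abelian indices were proved by Krattenthaler, Spiridonov and
Vartanov~\cite{ksv} and by Kapustin and Willett~\cite{kw}. In arbitrary rank,
Hwang, Yi and Yoshida~\cite{hyy} proved the index identity for Aharony's
duality. To our knowledge, neither of the two conjectures has been proved for
general $N$.

More is known for partition functions on the three-sphere. For the round
sphere the analogue of $I_1=J$ is due to Kapustin, Willett and
Yaakov~\cite{kwy}. Gulotta, Herzog and Pufu~\cite{ghp} and Assel~\cite{assel}
write such partition functions as traces, with one operator for each
fivebrane, and realize dualities by conjugation. The dualization algorithm of
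Comi, Hwang, Marino, Pasquetti and Sacchi~\cite{chmps} does this for the
squashed sphere, with kernels which compose to delta distributions. We use
the same picture. The difficulty is to produce a conjugating matrix for which
the multilateral sums converge.

Our solution resembles an inversion of Schlosser~\cite{schl}. He observed that the
summation of a bilateral series, in his case Bailey's ${}_6\psi_6$ series,
can serve as the orthogonality relation of two matrices which are not
triangular, and that the resulting inverse relations turn known identities
into new bilateral ones. Our matrix is different from his. We sum a series
over $\Z^N$ whose terms come from two difference operators, and show that the
sum is unchanged by Macdonald duality. This gives an inversion in which all
sums converge as power series.

Section~\ref{secpre} collects notation and the facts that we quote. The matrix
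inverse is stated and proved in Section~\ref{secmi}. In Section~\ref{secappl}
we apply it to prove both conjectures for all $N$, see
Theorems~\ref{dual} and \ref{enh}. Section~\ref{secmore} contains further
identities, among them mirror symmetry for circular quivers.

\section{Preliminaries}\label{secpre}
\subsection{Notation and constant terms}

As usual, $(y;q)_\infty=\prod_{j\ge0}(1-yq^j)$ and
$(y;q)_l=(y;q)_\infty/(yq^l;q)_\infty$ for $l\in\Z$. For $m\in\Z^N$ we write
$z^m=\prod z_i^{m_i}$, $q^mz=(q^{m_i}z_i)_i$ and $\Sigma m=\sum m_i$. We call
$m$ \emph{dominant} if $m_1\ge\dots\ge m_N$.

Our identities can be checked one homogeneous component at a time. We may
therefore take the $a_i$ to be positive real multiples of an indeterminate
$\ep$, with $q=\ep^4$. Put
\begin{equation*}
a_1=v\alpha,\quad a_2=v/\alpha,\quad a_3=u\beta,\quad a_4=u/\beta,\qquad
uv=q^{1/2}=\ep^2,
\end{equation*}
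where $\alpha,\beta,u/\ep,v/\ep$ are positive reals. The letter $s$ denotes
one of $u,v$, and $\bar s$ the other.

We work over $\mathbb K=\mathbb R((\ep))$, with
$\|c\|=2^{-\operatorname{ord}c}$. Let $\mathcal T$ be the ring of series
$\sum_{l\in\Z^N}c_lz^l$ with $c_l\to0$. Its norm $\max\|c_l\|$ is
multiplicative, so $\mathcal T$ has no zero divisors.

Our integrands are built from Laurent polynomials and convergent products of
factors $(1-cz^l)^{\pm1}$. Such an expression is \emph{regular} on the torus
$\|z_i\|=r_i$ if $\|c\|r^l\ne1$ for every factor of its denominator. Geometric
series then give its Laurent expansion on that torus, and the expansion stays
the same while $r$ moves through tori on which the expression is regular. The
symbol $\CT$ refers to $r_i=1$. Thus we have the \emph{shift rule}: the
substitution $z=q^{m/2}x$ preserves the constant term of an expression which
is regular on the tori
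\begin{equation}\label{path}
\|z_i\|=\|q\|^{\theta m_i/2},\qquad 0\le\theta\le1.
\end{equation}

Let $\pi_s(y)=(qy/s;q)_\infty/(sy;q)_\infty$. For $l\in\Z$ we put
\begin{equation}\label{hgl}
h_s(y,l)=\bar s^{\,|l|}\chi(sy,s/y;l)
=\bar s^{\,l}\,\pi_s(q^{l/2}y)\,\pi_s(q^{l/2}/y).
\end{equation}
For $l<0$ the second equality follows from
\begin{equation}\label{rev}
(y;q)_j=(-y)^jq^{\binom j2}(q^{1-j}/y;q)_j.
\end{equation}
We need one instance of the abelian mirror identity of \cite{ksv},\cite{kw}:
\begin{equation}\label{heine}
\frac{(v^2;q)_\infty}{(u^2;q)_\infty}\CT h_v(y,l)=\CT\big[y^l\,h_u(y,0)\big].
\end{equation}
Both sides are even in $l$. For $l\ge0$, by the $q$-binomial theorem, the two
constant terms are
\begin{equation*}
u^l\,{}_2\phi_1(u^2,u^2;q;q,v^2q^l)\quad\text{and}\quad
u^l\frac{(v^2;q)_l}{(q;q)_l}\,{}_2\phi_1(v^2,v^2q^l;q^{l+1};q,u^2),
\end{equation*}
so \eqref{heine} is Heine's transformation \cite[Eq.~(1.4.1)]{gr}.

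Finally, we need the weights
\begin{equation*}
\Delta^s_m(z)=\prod_{i\ne j}
\frac{(q^{|m_i-m_j|/2}z_i/z_j;q)_\infty}{(s^2q^{|m_i-m_j|/2}z_i/z_j;q)_\infty},
\qquad \mu_m=\frac{\Delta^u_m\Delta^v_m}{V_m}.
\end{equation*}
The factors of $V_m$ occur in the numerator of $\Delta^s_m$. In quotients they
are always understood to be cancelled.

\subsection{Macdonald operators}

Fix $s$ and put $t=s^2$. We consider difference operators
$f=\sum_mf_m(x)T^m$ with finitely many rational coefficients, where $T^m$
replaces $x$ by $q^mx$. Let
\begin{equation*}
c_m(x)=\prod_{i,j:\ m_i>m_j}s^{m_j-m_i}
\frac{(tx_i/x_j;q)_{m_i-m_j}}{(x_i/x_j;q)_{m_i-m_j}},
\end{equation*}
and let $c^+_m$ be the same product taken over $i<j$. Then $c^+_m=c_m$ for
dominant $m$, and
\begin{equation}\label{cocycle}
c^+_{m+n}(x)=c^+_m(x)\,c^+_n(q^mx).
\end{equation}
Considering one pair $\{i,j\}$ at a time and using \eqref{rev}, we find that
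$c_m/c_m^+$ is the same for $s=u$ and $s=v$, and that for $z=q^{m/2}x$
\begin{align}
s^{-\langle m\rangle}\Delta^s_m(z)&=c_m(x)\,\Delta^s_0(x),\label{w1}\\
\mu_m(z)&=\mu_0(x)\,c_m(x)\,c_{-m}(q^mx).\label{w2}
\end{align}
The \emph{symbol} of $f$ is the family
\begin{equation*}
\hat f(z,m)=f_m(x)/c_m(x),\qquad z=q^{m/2}x,\quad m\in\Z^N.
\end{equation*}

Let $B$ be the algebra of symmetric Laurent polynomials in $x$ over
$\mathbb K$. We denote its elementary symmetric functions by $e_r$ and its
power sums by $p_k$. For a symmetric Laurent polynomial $p$ in $r$ variables,
put
\begin{equation*}
E_r[p]=\sum_{I\subseteq\{1,\dots,N\},\ |I|=r}p(x_I)\,c_{1_I}(x)\,T^{1_I},
\qquad E_r=E_r[1],
\end{equation*}
where $1_I$ is the indicator vector of $I$. The $E_r$ are Macdonald's
operators. For dominant $\lambda$ let
$\zeta_\lambda=(q^{\lambda_i}s^{N+1-2i})_i$. We quote the following from
\cite[Ch.~VI, (4.13), (4.15), (6.6), (6.11)]{mac}. The $E_r$ commute, and $B$
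has a basis $(P_\lambda)$, indexed by dominant $\lambda$, with
\begin{equation}\label{mac1}
E_rP_\lambda=e_r(\zeta_\lambda)P_\lambda,\qquad P_\lambda(\zeta_0)=1,\qquad
P_\lambda(\zeta_\nu)=P_\nu(\zeta_\lambda).
\end{equation}
Moreover, with a subscript indicating the variables acted on,
\begin{equation}\label{mac2}
(E_r)_x\Pi=(E_r)_y\Pi,\qquad \Pi(x,y)=\prod_{i,j}\pi_{\bar s}(x_iy_j).
\end{equation}
These facts apply because $q^it^j\neq1$ for $i,j\ge0$ not both zero. One
passes from partitions to all dominant $\lambda$ by multiplying with powers
of $e_N$.

Write $b\mapsto b(Y)$ for the homomorphism on $B$ with $e_r\mapsto E_r$. Let
$A$ be the algebra generated by all $b$ and $b(Y)$, $b\in B$. It contains
every $E_r[p]$, since
\begin{equation}\label{comm}
[E_r[p],p_k]=(q^k-1)E_r[p\,p_k].
\end{equation}
Let $f\in A$ have support $S=\{m:f_m\ne0\}$, let $m\in S$, and write
$\prod_{n\in S\setminus\{m\}}(w-e_1(q^nx))=\sum_jr_j(x)w^j$. Then
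\begin{equation}\label{interp}
f_m(x)\prod_{n\in S\setminus\{m\}}\big(e_1(q^mx)-e_1(q^nx)\big)
=\sum_jr_j(x)\,f(e_1^j).
\end{equation}
In particular, $A$ acts faithfully on $B$.

By \eqref{mac1}, the bilinear form on $B$ which sends $b,b'$ to
$(b(Y)b')(\zeta_0)$ is symmetric and nondegenerate. The operators $b$ and
$b(Y)$ are adjoint with respect to it. Taking adjoints therefore defines an
anti-involution $\varphi$ of $A$ with
\begin{equation*}
\varphi(b)=b(Y),\qquad\varphi(b(Y))=b.
\end{equation*}
This is Cherednik's anti-involution~\cite{cher}.

We also use the following maps on families $\eta(z,m)$:
\begin{align*}
(\tau\eta)(z,m)&=z^m\eta(z,m),&(\iota\eta)(z,m)&=\eta(z,-m),\\
(\rho\eta)(z,m)&=\eta(1/z,-m),&
(G_{a,b}\eta)(z,m)&=b^{\Sigma m}\eta(az,m).
\end{align*}
Through symbols they act on difference operators. There $\tau$, $\rho$ and
$G_{a,b}$ are the automorphisms sending $(x_i,T_i)$ to $(x_i,q^{1/2}x_iT_i)$,
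$(1/x_i,T_i^{-1})$ and $(ax_i,bT_i)$, respectively. By \eqref{w1}, $\iota$ is
the anti-automorphism
$f\mapsto(\Delta_0^s)^{-1}\big(\sum T^{-m}f_m\big)\Delta^s_0$. Both $\iota$
and $\rho$ send $b(Y)$ to $\bar b(Y)$, where $\bar b(x)=b(1/x)$, and
$\tau^{\pm1}E_r$ has the form $E_r[p]$. So all these maps and their inverses
preserve $A$.

\subsection{Inverse relations}

Let $M$ be the space of families $\eta(z,m)\in\mathcal T$, $m\in\Z^N$, which
are invariant under simultaneous permutations of $z$ and $m$ and tend to $0$
as $m\to\infty$. It carries the maximum norm. Taking coefficients identifies
$M$ with the space of null sequences indexed by
$\Lambda=(\Z^N\times\Z^N)/S_N$, the set of multisets of $N$ points in $\Z^2$.

A continuous operator $\Phi$ on $M$ is a bounded matrix
$(\Phi_{\lambda\nu})_{\lambda,\nu\in\Lambda}$ whose columns are null
sequences. If it satisfies the orthogonality relation
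\begin{equation}\label{orth}
\sum_{\nu\in\Lambda}\Phi_{\lambda\nu}\Phi_{\nu\kappa}=\delta_{\lambda\kappa},
\end{equation}
then for null sequences we have the \emph{inverse relations}
\begin{equation}\label{invrel}
\sum_\nu\Phi_{\lambda\nu}\,\xi_\nu=\eta_\lambda\ \text{ for all }\lambda
\quad\Longleftrightarrow\quad
\sum_\lambda\Phi_{\nu\lambda}\,\eta_\lambda=\xi_\nu\ \text{ for all }\nu.
\end{equation}
An operator $U$ is \emph{completely continuous} if it is a norm limit of
operators of finite rank. It then has a trace, the sum of its diagonal
entries. For continuous $U'$ the products $UU'$ and $U'U$ are completely
continuous and have the same trace (Serre~\cite{serre}).

On $M$ we have the symmetric bilinear form
\begin{equation*}
(\eta,\eta')=\frac1{N!}\sum_{m\in\Z^N}\CT\big[\mu_m(z)\,\eta(z,m)\,\eta'(z,-m)\big].
\end{equation*}
It has norm at most $1$ and is preserved by $\iota$ and $\rho$. Modulo $\ep$,
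the weight $\mu_m$ is the product of the factors $1-z_i/z_j$ with $i\ne j$ and
$m_i=m_j$. This product is positive almost everywhere on the complex unit
torus. Hence $(\rho\eta,\eta)$ is positive modulo $\ep$ if $\|\eta\|=1$, and so
\begin{equation}\label{norm}
\|(\rho\eta,\eta)\|=\|\eta\|^2\qquad\text{for all }\eta\in M.
\end{equation}

For $b\in B$ define $(b\eta)(z,m)=b(q^{-m/2}z)\eta(z,m)$ and
$(\eta b)(z,m)=b(q^{m/2}z)\eta(z,m)$. On symbols these are the products of
operators. The families $b\eta$ and $\eta b$ need not tend to $0$, but they
can be paired with any $\eta'$ of finite support, and then
$(\eta'b,\eta)=(\eta',b\eta)$ and $(b\eta',\eta)=(\eta',\eta b)$.

\section{A multilateral matrix inverse}\label{secmi}

All identities in this paper are derived from the following inversion.

\begin{Theorem}\label{mmi}
The map $f\mapsto\hat f$ embeds $A$ as a dense subspace of $M$, and $\varphi$
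extends to an isometry $\Phi$ of $M$ which preserves the bilinear form. The
matrix $(\Phi_{\lambda\nu})$ is the same for $s=u$ and $s=v$, and it satisfies
\eqref{orth}. Furthermore, $\Phi\rho=\rho\Phi$, $\Phi G_{a,b}=G_{b,a}\Phi$ for
nonzero real $a,b$, and
\begin{equation}\label{braid}
\Phi\tau\Phi=\tau\Phi\tau^{-1}\iota,\qquad
\Phi\tau^{-1}\Phi=\tau^{-1}\Phi\tau\rho\iota.
\end{equation}
\end{Theorem}

\begin{Remark}
The symbols of $e_1$ and $E_1$ are two coordinate vectors which $\Phi$
interchanges. So $\Phi$ is not triangular for any ordering of $\Lambda$. On
$A$, the relations \eqref{braid} belong to Cherednik's action of the modular
group~\cite{cher}. Step~1 below gives pole conditions of the kind found by
Ginzburg, Kapranov and Vasserot~\cite{gkv}, and Step~2 is the familiar
argument with minuscule monopole operators (cf.\ \cite{bfn}). Our bilinear
form is, up to a constant, the Schur index with line operators~\cite{gkl}.
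The idea of completing the algebra with respect to it is taken from Gaiotto
and Teschner~\cite{gt}.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{mmi}]
\emph{Step 1. Poles.} Let $f\in A$. We claim that $\hat f(z,m)$ is a Laurent
polynomial divided by factors of the form
\begin{equation}\label{poles}
1-q^{k+|m_i-m_j|/2}z_i/z_j,\qquad k\ge1.
\end{equation}
The poles of $f_m$ lie on divisors $x_j=q^kx_i$, as is clear from the
generators. The right side of \eqref{interp} is a Laurent polynomial. For
$n\neq m$, the linear form $e_1(q^mx)-e_1(q^nx)$ vanishes on $x_j=q^kx_i$ only
if $n$ agrees with $m$ outside $\{i,j\}$ and $(n_i,n_j)=(m_j+k,m_i-k)$. So the
pole is at most simple, and it is absent for $k=m_i-m_j$.

Next, $f_m$ vanishes on $x_j=tq^kx_i$ for $0\le k<m_i-m_j$. This holds for
$f=1$ and is preserved by left multiplication with $B$ and $E_N^{-1}$. For
$E_r$, consider a term $c_{1_I}(x)f_{m-1_I}(q^{1_I}x)$ of $(E_rf)_m$. Its
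second factor vanishes by induction unless $k=0$, $i\in I$ and $j\notin I$,
and in that case its first factor vanishes.

Division by $c_m$ now proves the claim. In particular $\hat f\in M$, and we
identify $f$ with $\hat f$.

\emph{Step 2. Density.} For dominant $m$ and $b\in B$ consider
\begin{equation*}
f=b\prod_{r:\ m_r>m_{r+1}}\big(E_r[p^{(r)}]\,E_r^{m_r-m_{r+1}-1}\big)\cdot E_N^{m_N},
\end{equation*}
with $r$ decreasing from left to right. Its support consists of permutations
of $m$ and of vectors below $m$ in the dominance order. Only the sets
$I=\{1,\dots,r\}$ contribute to $f_m$. By \eqref{cocycle},
\begin{equation*}
f_m(x)=c_m(x)\,b(x)\prod_rp^{(r)}(q^{m_{r+1}-m_N}x_1,\dots,q^{m_{r+1}-m_N}x_r).
\end{equation*}
The quotients $f_m/c_m$ obtained in this way span all Laurent polynomials
invariant under the stabilizer of $m$. By induction on the dominance order,
the elements of $A$ supported in a box $[-L,L]^N$ are dense among the elements
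of $M$ supported there. Thus $A$ is dense in $M$. With \eqref{norm} it also
follows that a symmetric family with values in $\mathcal T$, whether or not it
tends to $0$, is determined by its pairings with $A$.

\emph{Step 3. The summation.} By \eqref{poles}, the product
$\mu_m(z)\hat f(z,m)\hat g(z,-m)$ is regular on the tori \eqref{path} for
$f,g\in A$. The shift rule and \eqref{w2} turn it into
$\mu_0(x)f_m(x)g_{-m}(q^mx)$. Now the sum over $m$ can be carried out:
\begin{equation}\label{sum}
(f,g)=\ell(fg),\qquad\text{where}\quad
\ell(f)=\frac1{N!}\CT[\mu_0f_0].
\end{equation}
The left side is symmetric, so $\ell(fg)=\ell(gf)$. We call a linear
functional on $A$ with this property \emph{central}.

\emph{Step 4. The relations on $A$.} The relations with $\rho$ and $G_{a,b}$
are clear on generators. The second one says that $\varphi$ interchanges the
degree in $x$ and the degree in $T$. For $\sigma,\sigma'\in\{1,-1\}$ put
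$X_\sigma=\sum x_i^\sigma$ and $Y_\sigma=\varphi(X_\sigma)$. A comparison of
symbols gives
\begin{equation*}
Z_{\sigma,\sigma'}:=\tau^{\sigma\sigma'}Y_{\sigma'}
=\frac{[Y_{\sigma'},X_\sigma]}{q^{\sigma\sigma'/2}-q^{-\sigma\sigma'/2}},
\qquad\text{whence}\quad\varphi(Z_{\sigma,\sigma'})=Z_{\sigma',\sigma}.
\end{equation*}
With $\varphi$ in place of $\Phi$, all four sides in \eqref{braid} are
automorphisms of $A$ which fix $Y_\sigma$. Both sides of the first relation
send $X_\sigma$ to $Z_{\sigma,\sigma}$. Both sides of the second send it to
$Z_{\sigma,-\sigma}$.

It remains to show that an automorphism $\psi$ which fixes $X_{\pm1}$ and
$Y_{\pm1}$ and preserves both degrees is the identity. The centralizer of
$X_1$ is $B$, so $\psi(B)=B$. By \eqref{comm}, $\psi$ fixes every $E_1[x^k]$,
and therefore $\psi(p_k)-p_k$ commutes with $E_1$. This element of $B$ is
then invariant under every $T_i$, hence constant. For $k\neq0$ it is zero by
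homogeneity. So $\psi$ fixes $B$ pointwise. The same argument for
$\varphi\psi\varphi$ shows that $\psi$ fixes all $b(Y)$.

\emph{Step 5. Invariance of the sum.} We show that every central functional
$\ell'$ satisfies $\ell'\circ\tau=\ell'$. Let $f$ have degree $d$ in $T$.
Since $e_N^{-1}fe_N=q^df$, we have $\ell'(f)=\ell'(\tau f)=0$ if $d\neq0$.
Let $d=0$, and let $f$ be supported in $[-L,L]^N$. For $m$ in this box with
$\Sigma m=0$, consider the $NL$ quantities $q^jx_i$ with $-L\le j<m_i$. Their
power sums are
\begin{equation*}
\big(p_k(q^mx)-q^{-kL}p_k(x)\big)/(q^k-1).
\end{equation*}
By Newton's identities their product is $P(x,q^mx)$, for some
$P\in B\otimes B$ which does not depend on $m$. Now $P(x,x)$ is a unit of $B$,
and
\begin{equation*}
P(x,q^mx)/P(x,x)=\prod_ix_i^{m_i}q^{m_i(m_i-1)/2}=z^m.
\end{equation*}
Hence $\tau f=\sum_jb_jfb_j'$ with $b_j,b_j'\in B$ and $\sum_jb_j'b_j=1$. This
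gives $\ell'(\tau f)=\ell'(f)$.

Both $\ell$ and $\ell\circ\varphi$ are central. Composing $\ell$ with the two
sides of $\varphi\tau\varphi=\tau\varphi\tau^{-1}\iota$ therefore gives
$\ell=\ell\circ\varphi\circ\iota$. As $\ell\circ\iota=\ell$, we obtain
$\ell\circ\varphi=\ell$.

\emph{Step 6. Conclusion.} By \eqref{sum},
$(\varphi f,\varphi g)=\ell(\varphi(gf))=(f,g)$. Since $\varphi$ commutes with
$\rho$, it is an isometry by \eqref{norm}. It extends to $M$ by density, and
so do $\varphi^2=1$ and the relations of Step~4. Finally, the quotient of the
two versions of $c_m$, for $s=u$ and $s=v$, is also the quotient of the two
versions of $c_m^+$, and so satisfies \eqref{cocycle}. Identifying operators
with equal symbols is therefore an isomorphism between the two algebras $A$.
It fixes $B$ and the $E_r$, so the two versions of $\varphi$ agree.
\end{proof}

\section{Some applications}\label{secappl}

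The indices are traces of products of two kinds of operators on $M$. The
first, $D_s$, is multiplication by $\prod_ih_s(z_i,m_i)$. The second is
\begin{equation*}
(Q_s\eta)(z,m)=\frac{V_m(z)}{N!\,\Delta^s_m(z)}\sum_{n\in\Z^N}
\CT_w\big[K_s(z,m;w,n)\,\Delta^{\bar s}_n(w)\,\eta(w,n)\big],
\end{equation*}
where
\begin{equation*}
K_s(z,m;w,n)=\frac{(s^2;q)_\infty^N}{(\bar s^2;q)_\infty^N}\,
\bar s^{\,-\langle m\rangle-\langle n\rangle}\prod_{i,j}h_s(z_i/w_j,m_i-n_j).
\end{equation*}
They represent a D5-brane and an NS5-brane. The operator $Q_s$ is an analogue
of the $Q$-operators of the Ruijsenaars model (cf.\ \cite{rr}). Its kernel
$K_s$ has order $d(m,n)$ in $\ep$, and for dominant $m,n$
\begin{equation}\label{dist}
d(m,n)=\sum_{l\in\Z}\big(\#\{i:m_i\le l\}-\#\{j:n_j\le l\}\big)^2
\ge\sum_i|m_i-n_i|.
\end{equation}
Hence $D_s$ and $Q_s$ are continuous. Both commute with $\rho$ and are
symmetric for the bilinear form.

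In our first application we show that $\Phi$ transforms $Q_v$ into $D_u$, see
Theorem~\ref{wall}. The known identity which we invert here is \eqref{heine}.
The second and third applications are the two conjectures.

We begin with the first. Take $s=u$, so that $t=u^2$. Write $X=X_1$, $Y=E_1$
and $Z=Z_{1,1}=q^{1/2}E_1[x]$.

\emph{Step 1. Contiguous relations.} We claim that both $U=D_u$ and
$U=\Phi Q_v\Phi$ satisfy, for $f,g\in A$ and $b\in B$,
\begin{align}
U(bg)=b\,Ug,\qquad U(gb)&=(Ug)\,b,\label{rel1}\\
\big(f,U((vY-Z)g)\big)&=\big(f(Y-vZ),Ug\big).\label{rel2}
\end{align}
For $D_u$, \eqref{rel1} is clear. Put $\varpi(x)=\prod_i\pi_u(x_i)$. The
factors $h_u(z_i,m_i)$ are regular on the tori \eqref{path}. So the proof of
\eqref{sum}, together with \eqref{hgl}, gives
\begin{equation*}
(f,D_ug)=\frac1{N!}\CT\Big[\mu_0(x)\,\varpi(1/x)\,
\big((G_{1,v}f)\,\varpi\,g\big)_0\Big].
\end{equation*}
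We have $Y-vZ=E_1[1-qx/u]$ and $vY-Z=vE_1[1-ux]$. Thus \eqref{rel2} follows
from the operator identity $E_1[1-qx/u]\,\varpi=\varpi\,E_1[1-ux]$.

For $Q_v$, put $\tilde f=G_{1,u^N}f$ and $g^\dagger=\rho\iota g$. In the double
sum for $(f,Q_vg)$ replace $w$ by $1/w$. It becomes a nonzero constant times
\begin{equation*}
\sum_{m,n}u^{-\langle m\rangle-\langle n\rangle}
\CT\Big[\Delta^u_m(z)\Delta^u_n(w)\,\hat f(z,m)\,\widehat{g^\dagger}(w,n)
\prod_{i,j}h_v(z_iw_j,m_i+n_j)\Big].
\end{equation*}
The shift rule allows the simultaneous substitution $z=q^{m/2}x$,
$w=q^{n/2}y$. By \eqref{hgl} and \eqref{w1} the result is
\begin{equation}\label{qform}
\CT\Big[\Delta^u_0(x)\Delta^u_0(y)\,\Pi(1/x,1/y)\;
\tilde f_x\,\tilde g^\dagger_y\,\Pi(x,y)\Big].
\end{equation}
Now consider the rational function
\begin{equation*}
R(w)=\prod_i\frac{tw-x_i}{w-x_i}\prod_j\frac{1-vwy_j}{1-tvwy_j}.
\end{equation*}
Its residues at the points $x_i$, and at the points $1/tvy_j$, add up to
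\begin{equation*}
(t-1)u^{N-1}\frac{E_1[x]_x\Pi}{\Pi}\qquad\text{and}\qquad
-\frac{(t-1)u^{N-1}}{tv}\,\frac{E_1[1/y]_y\Pi}{\Pi},
\end{equation*}
respectively. The coefficient of $1/w$ at infinity is
$(1-1/t)(\sum x_i-\sum1/vy_j)$. The residue theorem therefore gives
\begin{equation}\label{mac3}
(vX-u^NZ)_x\,\Pi=(X_{-1}-u^NvZ_{-1,1})_y\,\Pi.
\end{equation}
The map $\dagger$ reverses products, fixes $b(Y)$, and sends $X,Z$ to
$X_{-1},Z_{-1,1}$. Inserting \eqref{mac2} and \eqref{mac3} in \eqref{qform},
we obtain
\begin{align*}
\big(fb(Y),Q_vg\big)&=\big(f,Q_v(b(Y)g)\big),\\
\big(f(vX-Z),Q_vg\big)&=\big(f,Q_v((X-vZ)g)\big).
\end{align*}
Replace $f,g$ by $\varphi f,\varphi g$, and use $\varphi(Z)=Z$ and the symmetry
of $Q_v$. This gives \eqref{rel1} and \eqref{rel2} for $\Phi Q_v\Phi$.

\emph{Step 2. The value at $1$.} Let $M_0$ be the closure of $B$, that is, the
part of $M$ supported at $m=0$. Write $\eta_0$ for the component of $\eta$ in
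$M_0$. The $m$th component of $X\eta-\eta X$ is $\eta(z,m)$ times
$\sum_i(q^{-m_i/2}-q^{m_i/2})z_i$, so
\begin{equation}\label{conc}
\|\eta-\eta_0\|\le\|X\eta-\eta X\|.
\end{equation}
Let $\gamma=\Phi Q_v\Phi1$. By \eqref{rel1} and \eqref{conc}, $\gamma\in M_0$,
and $\Phi Q_v\Phi$ acts on $M_0$ as multiplication by $\gamma$. We show that
$\gamma=D_u1$.

Let $\xi_m=\sum_{n\in S_Nm}c_nT^n$. Its symbol, the indicator function of the
orbit of $m$, lies in $M$. In this step, limits are taken as all differences
$m_i-m_{i+1}$ tend to $+\infty$. Fix $b=\sum_kb_kx^k\in B$. By
\eqref{cocycle}, the symbol of $b(Y)\xi_m$ at $m+k$ is eventually
\begin{equation}\label{ratio}
b(Y)_k(x)/c_k^+(x),\qquad x=q^{-(m+k)/2}z.
\end{equation}
This is a rational function of the ratios $x_{i+1}/x_i$ which does not depend
on $m$. It is regular at the origin, where its value is $b_k$. Indeed, this is
immediate for $b=e_r$ and $b=e_N^{-1}$, and it passes to products by
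\eqref{cocycle}. The ratios $x_{i+1}/x_i$ tend to $0$ in norm. Hence
\begin{equation}\label{free}
b(Y)\xi_m=\sum_kb_k\xi_{m+k}+o(1),\qquad
\xi_mb(Y)=\sum_kb_k\xi_{m+k}+o(1)
\end{equation}
in $M$, where the second formula follows from the first by applying $\iota$.

The ratios stay small on the tori \eqref{path} which belong to $-(m+k)$, so
\eqref{ratio} is regular there. Thus the proof of \eqref{sum} also applies to
$f\in A$ and $g=b(Y)\xi_m$ or $g=\xi_m$. It gives
$(f,b(Y)\xi_m)=(fb(Y),\xi_m)$ and, after applying $\iota$,
$(f,\xi_mb(Y))=(b(Y)f,\xi_m)$.

We now use the inverse relations \eqref{invrel}. Put $\eta=\Phi\xi_m$, so that
$\xi_m=\Phi\eta$, $\xi_{-m}=\Phi\rho\eta$ and $\|\eta\|=1$. The last two
identities say that
\begin{equation*}
\Phi(b(Y)\xi_m)=\eta b,\qquad\Phi(\xi_mb(Y))=b\eta.
\end{equation*}
By \eqref{free}, $\eta b$ stays bounded and $X\eta-\eta X\to0$. So
$\eta-\eta_0\to0$ by \eqref{conc}. Consider the functionals
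$\ell_m(p)=(\rho\eta_0,\eta_0p)$ on $M_0$, which have norm at most $1$. Since
$\mu_m\to1$,
\begin{equation*}
\ell_m(b)=(\rho\eta,\eta b)+o(1)=(\xi_{-m},b(Y)\xi_m)+o(1)\to\CT b.
\end{equation*}
As $B$ is dense in $M_0$, we have $\ell_m(p)\to\CT p$ for all $p\in M_0$.
Consequently
\begin{equation}\label{lim1}
\big(\xi_{-m},Q_v(b(Y)\xi_m)\big)=(\Phi Q_v\Phi\rho\eta,\eta b)
=\ell_m(\gamma b)+o(1)\to\CT[\gamma b].
\end{equation}

This limit can also be computed directly. We have
\begin{equation*}
(\xi_{-m},Q_v\xi_{m+k})
=\CT\big[\Delta^u_m(z)\Delta^u_{m+k}(w)K_v(z,m;w,m+k)\big].
\end{equation*}
Eventually $d(m,m+k)=\sum|k_i|$. The weights $\Delta^u$ tend to $1$, and so do
the infinite products in the factors of $K_v$ with $i\ne j$. By \eqref{heine}
the limit is therefore $\CT[z^k\prod_ih_u(z_i,0)]$. With \eqref{free} and
\eqref{lim1} we obtain $\CT[\gamma b]=\CT[b\prod_ih_u(z_i,0)]$ for all
$b\in B$. Hence $\gamma=D_u1$.

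\emph{Step 3. Propagation.} Let $U=\Phi Q_v\Phi-D_u$ and
$A'=\{g\in A:Ug=0\}$. By Step~2, $1\in A'$. The space $A'$ is stable under
$\rho$. By Step~1 it is stable under multiplication by $B$ on either side and
under left multiplication by $E_1[1-ux]$. By \eqref{comm} it is then stable
under left multiplication by $E_1[x^k(1-ux)]$ for all $k\ge0$.

Let $S$ be the union of the supports of the elements of $A'$. Then $0\in S$
and $S=-S$. For $g\in A'$, the coefficient of $T^n$ in $E_1[x^k(1-ux)]g$ is
\begin{equation*}
\sum_ix_i^k(1-ux_i)\,c_{1_{\{i\}}}(x)\,g_{n-1_{\{i\}}}(q^{1_{\{i\}}}x).
\end{equation*}
If this vanishes for all $k$, then each term vanishes, by Vandermonde's
determinant. So $S$ is closed under adding unit vectors, and $S=\Z^N$.

Now let $f\in A$ and $m\in\Z^N$, and choose $g\in A'$ with $g_m\neq0$. By
Galois theory, the functions $b(x)$ and $b(q^mx)$, $b\in B$, generate the
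field of rational functions invariant under the stabilizer of $m$. Hence
\begin{equation*}
f_m(x)/g_m(x)=P'(x,q^mx)/P''(x,q^mx)\qquad\text{with }P',P''\in B\otimes B.
\end{equation*}
Let $P(x,y)=\prod_n(e_1(y)-e_1(q^nx))\in B\otimes B$, where $n$ runs over the
supports of $f$ and $g$ with the orbit of $m$ removed. For the two-sided action
of $B\otimes B$ we then have $PP''\cdot f=PP'\cdot g\in A'$. By \eqref{rel1},
$PP''\cdot Uf=0$. On the $m$th component, $PP''$ acts by a nonzero Laurent
polynomial, so $(Uf)(z,m)=0$. Thus $U$ vanishes on $A$, and hence on $M$.

We have shown that $\Phi Q_v\Phi=D_u$. Since $\Phi$ does not depend on $s$, we
may interchange $u$ and $v$. Further, $D_s$ commutes with $\tau$, $\iota$ and
$\rho$. By \eqref{braid}, conjugating $D_s$ by $\Phi\tau^{\pm1}\Phi$ is
therefore the same as conjugating it by $\tau^{\pm1}\Phi$. This proves the
following.

\begin{Theorem}\label{wall}
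Let $s\in\{u,v\}$ and put $Q_s^{(k)}=\tau^kQ_s\tau^{-k}$. Then
\begin{equation*}
\Phi Q_s\Phi=D_{\bar s},\qquad\Phi D_s\Phi=Q_{\bar s},\qquad
\Phi Q_s^{(1)}\Phi=Q_s^{(1)},\qquad\Phi Q_s^{(-1)}\Phi=Q_s^{(-1)}.
\end{equation*}
\end{Theorem}

For our second application we write the indices as traces. Consider an operator
\begin{equation*}
\eta\mapsto\frac1{N!}\sum_{m'}\CT_{z'}\big[H(z,m;z',m')\,\eta(z',m')\big].
\end{equation*}
Suppose that $H$ is symmetric in each pair of arguments, that for fixed $m,m'$
it is a Laurent series whose coefficients tend to $0$, and that its norm tends
to $0$ as $(m,m')\to\infty$. Then the operator is completely continuous, with
trace $\frac1{N!}\sum_m\CT H(z,m;z,m)$.

This applies to $Q_sD_s$ and $D_sQ_s$, by \eqref{dist} and because
$h_s(y,l)$ has order $|l|$ in $\ep$. It also applies to $Q_v\tau^{-k}Q_u$ for
$k\ge1$. Indeed, the kernel of that product is a sum over $n$ of coefficients
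of $w^{kn}$. Apart from a monomial of order $d(m,n)+d(n,m')$ in $\ep$ and at
most $N^2$ factors $1-w_i/w_j$, the expression to be expanded consists of
factors $(1-cy)^{\pm1}$ with $\|c\|\le\|\ep\|$ and $y$ a ratio of two
variables. So the $n$th term has order at least
\begin{equation*}
d(m,n)+d(n,m')+\tfrac k2\textstyle\sum_i|n_i|-N^2,
\end{equation*}
which tends to infinity with $(m,n,m')$, by \eqref{dist}.

Writing out the kernels, and using
$\tau^kG_{a,b}\tau^{-k}=G_{a,\,b/a^k}$, we recognize \eqref{abjmgl} and
\eqref{adhmgl} as
\begin{align}
I_k&=\tr\big(\tau^kG_{\alpha,1}Q_v\tau^{-k}Q_uG_{1/\beta,1}\big)
=\tr\big(G_{\alpha/\beta,\,\alpha^{-k}}\,Q_v^{(k)}Q_u\big),\label{trI}\\
J&=\tr\big(G_{\alpha,\beta}\,Q_vD_v\big).\label{trJ}
\end{align}
In \eqref{trI} all weights $\Delta^u,\Delta^v$ cancel. The series $J$ is
invariant under $\alpha\mapsto1/\alpha$ and, by $m\mapsto-m$, under
$\beta\mapsto1/\beta$. Take $k=1$ in \eqref{trI} and conjugate first by $\Phi$,
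then by $\tau^{-1}$. By Theorem~\ref{wall},
\begin{equation*}
I_1=\tr\big(G_{1/\alpha,\,\alpha/\beta}\,Q_v^{(1)}D_v\big)
=\tr\big(G_{1/\alpha,\,1/\beta}\,Q_vD_v\big)=J.
\end{equation*}
This is the first conjecture.

\begin{Theorem}\label{dual}
Let $a_1,a_2,a_3,a_4$ be indeterminates, let $q=a_1a_2a_3a_4$, and let $N$ be
a positive integer. Then the series \eqref{abjmgl} and \eqref{adhmgl} satisfy
\begin{equation*}
I_1=J.
\end{equation*}
\end{Theorem}

Our third application concerns the symmetry of $I_k$. Visibly $I_k$ is
invariant under $a_1\leftrightarrow a_3$ and $a_2\leftrightarrow a_4$. To get
all permutations it suffices to add $a_1\leftrightarrow a_2$, which is
$\alpha\mapsto1/\alpha$. For $k=1$ this follows from Theorem~\ref{dual}. For
$k=2$ we conjugate in \eqref{trI} first by $\tau^{-1}$, then by $\Phi$:
\begin{equation*}
I_2=\tr\big(G_{\alpha/\beta,\,1/\alpha\beta}\,Q_v^{(1)}Q_u^{(-1)}\big)
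=\tr\big(G_{1/\alpha\beta,\,\alpha/\beta}\,Q_v^{(1)}Q_u^{(-1)}\big).
\end{equation*}
The two traces differ exactly by $\alpha\mapsto1/\alpha$. We have proved the
second conjecture.

\begin{Theorem}\label{enh}
For every positive integer $N$, the series $I_1$ and $I_2$ are invariant under
all permutations of $a_1,a_2,a_3,a_4$.
\end{Theorem}

\begin{Remark}
For $k\ge3$ the expansion of $I_k$ begins with $1+(a_1+a_3)(a_2+a_4)$, and all
other terms have degree at least $3$. So Theorem~\ref{enh} holds at no other
level.
\end{Remark}

\section{More identities}\label{secmore}

Theorem~\ref{wall} transforms each factor of a product separately, so it also
applies to longer products. We first take their traces and then their matrix
entries. All gauge groups below have the same rank $N$. Unequal ranks are not
treated in this paper.

\subsection{Some consequences of Theorem~\ref{wall}}

For a positive real $c$ put
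\begin{equation*}
D_s(c)=G_{c,1}D_sG_{c,1}^{-1},\qquad Q_s(c)=G_{1,c}Q_sG_{1,c}^{-1}.
\end{equation*}
Thus $D_s(c)$ is multiplication by $\prod_ih_s(cz_i,m_i)$, and the kernel of
$Q_s(c)$ has the additional factor $c^{\Sigma m-\Sigma n}$. Let $W(Q,D)$ be a
word in letters $Q(c)$ and $D(c)$, each with its own $c$, in which both kinds
occur. Two letters of different kinds are adjacent, so $W(Q_s,D_s)$ is
completely continuous.

The trace of $G_{\alpha,\beta}W(Q_v,D_v)$, written out as above, is the index
of the $\mathcal N=4$ circular quiver with one group $U(N)$ for each letter $Q$
and one fundamental hypermultiplet for each letter $D$. The parameters
$c,\alpha,\beta$ are its flavour and topological fugacities. Conjugating by
$\Phi$, we obtain the mirror symmetry proposed by Intriligator and
Seiberg~\cite{is} and by de Boer, Hori, Ooguri and Oz~\cite{dhoo}, at the
level of the full index.

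\begin{Corollary}\label{cor1}
For every such word $W$ and every $N$,
\begin{equation*}
\tr\big(G_{\alpha,\beta}\,W(Q_v,D_v)\big)=\tr\big(G_{\beta,\alpha}\,W(D_u,Q_u)\big).
\end{equation*}
\end{Corollary}

For $W=QD^r$ this equates the index of the ADHM theory with $r$ flavours and
that of the circular quiver $U(N)^r$ with one flavour.

Next we conjugate by $\Phi\tau$. This sends $D_v(c)$ to $Q_u(c)$ and
$G_{\alpha,\beta}$ to $G_{\beta/\alpha,\alpha}$. It sends $Q_v(c)$ to
$\tau Q_v(c)\tau^{-1}$, because $G_{c,1}\tau=\tau G_{c,c}$ and $G_{c,1}$
commutes with $Q_v$. We obtain the following extension of Theorem~\ref{dual}.

\begin{Corollary}\label{cor2}
For every such word $W$ and every $N$,
\begin{equation*}
\tr\big(G_{\alpha,\beta}\,W(Q_v,D_v)\big)
=\tr\big(G_{\beta/\alpha,\,\alpha}\,W(\tau Q_v\tau^{-1},Q_u)\big).
\end{equation*}
\end{Corollary}

The right side is the index of a circular Chern--Simons quiver with levels
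$0$ and $\pm1$, of the type studied by Imamura and Kimura~\cite{ik}.

\subsection{A constant term identity}

Since $\Phi1=1$, Theorem~\ref{wall} gives $(1,D_u1)=(1,Q_v1)$. This is the
equality of the half-indices of the D5 and NS5 interfaces between two $U(N)$
theories, which was proposed by Gaiotto and Okazaki~\cite{go}.

\begin{Corollary}\label{cor3}
Let $u$ and $v$ be indeterminates, and let $q=u^2v^2$. Then
\begin{multline*}
\CT\Big[\mu_0(z)\prod_{i=1}^Nh_u(z_i,0)\Big]\\
=\frac{(v^2;q)_\infty^N}{N!\,(u^2;q)_\infty^N}
\CT\Big[\Delta^u_0(z)\Delta^u_0(w)\prod_{i,j=1}^Nh_v(z_i/w_j,0)\Big].
\end{multline*}
\end{Corollary}

More generally, $(f,D_ug)=(\varphi f,Q_v\varphi g)$ for all $f,g\in A$, which
is the same identity with line operators inserted.

\end{document}
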